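\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amsfonts,amsthm,amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bn}{\mathbf{n}}

\title{Hyperscaling for the Yang-Lee Edge\\ and for Directed Branched Polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Hyperscaling at the Yang-Lee edge says that each correlation volume contains about one zero of the partition function in the critical window. We prove this, up to logarithms, for the nearest-neighbor Ising model on $\Z^3$ at every temperature above the critical one. The estimate holds at all distances from the edge and does not assume that critical exponents exist. It gives $3\nu=1+\sigma$, where $\sigma$ is the edge exponent and $\nu$ the correlation length exponent. The proof also applies to the dimer gas at negative activity, and so to directed branched polymers in $3+1$ dimensions. For that gas we further obtain $4\nu=1+\sigma$ on $\Z^4$, and Fisher's relation $\sigma=(D-2+\eta)/(D+2-\eta)$ for $3\le D\le 6$ whenever the density is finite at the edge.
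\end{abstract}

\noindent
Hyperscaling asserts that near a critical point each correlation volume contributes an amount of order one to the singular part of the free energy. It is expected up to the upper critical dimension, and it is the usual bridge between thermodynamic and geometric exponents. Proofs are scarce. For percolation, Kesten's argument \cite{K87} depends on planarity, and the treatment of higher dimensions in \cite{BCKS} starts from hypotheses on crossing clusters. In this letter we prove hyperscaling for the Yang-Lee edge of the three-dimensional Ising model, and for a model of directed branched polymers (DBP).

The zeros of the Ising partition function lie on the imaginary axis of the magnetic field \cite{LY52}. Above the critical temperature they leave a gap, and their density at distance $\delta$ from its edge is believed to behave like $\delta^\sigma$ \cite{KG71}. Fisher \cite{F78} argued that the edge is a critical point with upper critical dimension six, so that for $D\le6$
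\begin{equation}\label{hyper}
D\nu=1+\sigma,\qquad \sigma=\frac{D-2+\eta}{D+2-\eta}.
\end{equation}
The same singularity is expected for repulsive gases at negative activity \cite{LF95}. Imbrie's dimensional reduction \cite{I04} (see also \cite{D83,PS81,BI03}) then identifies the counting exponent $\theta$ of DBP in $D+1$ dimensions with $1+\sigma$, and their transverse exponent $\nu_\perp$ with $\nu$. It does not relate $\theta$ to $\nu_\perp$. For that purpose \cite{I04} appeals to (\ref{hyper}), in Family's form $\theta=D\nu_\perp$ \cite{Fam82}. Our main result is that for $D=3$ the susceptibility $\chi$ and the correlation length $\xi$ at distance $\delta$ from the edge obey
\[
\delta^2\,\chi\,\xi^3=|\log\delta|^{O(1)}.
\]

The edge has been studied extensively by series expansions and field theory, which give $\sigma\approx0.08$ for $D=3$ \cite{BP12}. On the rigorous side, Camia, Jiang and Newman \cite{CJN} proved that the first zero is monotone in the couplings. Jiang and Newman \cite{JN} showed that its limit is a singularity of the free energy, and is nonzero exactly when $\beta<\beta_c$. The recent paper \cite{BCS} compares the width of the gap with the zero-field mass as $\beta\uparrow\beta_c$ in the plane. We know of no earlier proof of either relation in (\ref{hyper}) for a short-range model on $\Z^D$ with $D\geq3$. The ideas that we borrow are credited where they are used.

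We consider two models on finite sets $\Lambda\subset\Z^D$, $D\ge3$, each with a parameter $t_u$ at every site. The first is the Ising model in an imaginary field,
\begin{equation}\label{ising}
Z_\Lambda=2^{-|\Lambda|}\sum_{\tau\in\{\pm1\}^\Lambda}\exp\Big(\sum_{uv}J_{uv}\tau_u\tau_v+i\sum_ut_u\tau_u\Big),
\end{equation}
where $uv$ runs over nearest-neighbor edges. Unless we say otherwise, $J_{uv}=\beta$ with $0<\beta<\beta_c$. The second is the dimer gas,
\begin{equation}\label{dimer}
Z_\Lambda=\sum_{\text{matchings }M}(-1)^{|M|}\prod_{u\text{ unmatched}}\lambda_u,\qquad \lambda_u=-t_u>0.
\end{equation}
For constant $\lambda$ this is $\lambda^{|\Lambda|}$ times the partition function of hard dimers at activity $-z$, with $z=\lambda^{-2}$. In both models put
\[
m_\Lambda(x)=-\frac{\partial\log Z_\Lambda}{\partial t_x},\qquad
R_\Lambda(x,y)=\frac{\partial m_\Lambda(x)}{\partial t_y},\qquad
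\kappa_\Lambda(x,y,v)=\frac{\partial R_\Lambda(x,y)}{\partial t_v}.
\]
For the Ising model $m_\Lambda(x)=-i\langle\tau_x\rangle$, and $R_\Lambda(x,y)$ is the truncated correlation $\langle\tau_x;\tau_y\rangle$.

When all $t_u$ equal $t$, the zeros of $Z_\Lambda$ in $t$ are real \cite{LY52,HL72}. Let $t_\Lambda$ be the smallest positive zero of (\ref{ising}), or the smallest zero of (\ref{dimer}). As $\Lambda\nearrow\Z^D$ it decreases to the edge $t_c$. This is positive for the Ising model \cite{JN} and finite for dimers \cite{HL72}. At $t=t_c-\delta$ we will see that $m_\Lambda(x)$ and $R_\Lambda(x,y)$ increase to limits $m(\delta)$ and $R_\delta(x-y)$. With $|x|$ the maximum norm, define
\[
\chi(\delta)=\sum_xR_\delta(x),\qquad
\frac1{\xi(\delta)}=-\lim_{n\to\infty}\frac{\log R_\delta(ne_1)}n,\qquad
\xi_2(\delta)^2=\frac{\sum_x|x|^2R_\delta(x)}{\chi(\delta)}.
\]
Let $\rho$ be the limiting distribution of zeros along cubes (taken in $(0,\pi)$ for the Ising model), and let $\cN(\delta)=\rho([t_c,t_c+\delta])$. We take $\delta\le\delta_0$, where $\delta_0=t_c/100$ for the Ising model and $\delta_0=1/100$ for dimers. Positive constants $c,C$ depend only on $D$, $\beta$ and any auxiliary exponents.

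\begin{theorem}\label{main}
Let $D=3$. For the Ising model with $0<\beta<\beta_c$, and for the dimer gas,
\begin{equation}\label{maineq}
\frac{c}{|\log\delta|}\le\xi(\delta)\,\big(\delta^2\chi(\delta)\big)^{1/3}\le C|\log\delta|
\qquad\text{for all }0<\delta\le\delta_0 .
\end{equation}
\end{theorem}

To avoid assuming that exponents exist, we define them as lower limits:
\[
\sigma=\liminf_{\delta\to0}\frac{\log(\delta\chi)}{\log\delta},\quad
\nu=\liminf_{\delta\to0}\frac{\log\xi}{|\log\delta|},\quad
D-2+\eta=\liminf_{x\to\infty}\frac{-\log R_0(x)}{\log|x|}.
\]
The last definition is used when $m$ is bounded, in which case $R_0=\lim_{\delta\to0}R_\delta$ is finite. Write $f\approx g$ if $f/g$ and $g/f$ are at most $C|\log\delta|^C$ for small $\delta$.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main}, $\cN(\delta)\approx\delta^2\chi\approx\xi^{-3}$ and $\xi_2\approx\xi$. Moreover $3\nu=1+\sigma$, and if one of $\sigma,\nu$ is a true limit, so is the other. If they are true limits and $\sigma>0$, then $\eta$ is a true limit and $\sigma=(1+\eta)/(5-\eta)$.
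\end{corollary}

For dimers we can continue up to the upper critical dimension.

\begin{theorem}\label{high}
Consider the dimer gas on $\Z^D$, $D\ge3$.

{\rm(a)} If $m$ is bounded, then $\eta\le0$ and
\[
\sigma=\min\Big\{\frac12,\ \frac{D-2+\eta}{D+2-\eta}\Big\}.
\]
In particular the second relation in (\ref{hyper}) holds for $D\le6$.

{\rm(b)} If $D=4$, then $4\nu=1+\sigma$, whether or not $m$ is bounded.
\end{theorem}

Here is what these results say about polymers. Place dimers of $\Z^D$ at heights $0,1,2,\ldots$, disjointly at each height. Require a single dimer at height $0$, and require every other dimer to overlap one at the height just below it. These are the lattice DBP of \cite{I04}, with the edges of $\Z^D$ as the underlying space, and they are Viennot's pyramids \cite{V86}. Let $d_N$ be the number with $N$ dimers whose lowest dimer covers the origin. Dimensional reduction reads
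\[
\lambda m=1+\sum_{N\ge1}d_Nz^N,\qquad\text{so that}\qquad d_N=\int t^{2N}\rho(dt).
\]
For $x\ne0$, $\lambda^2R_\delta(x)$ counts these polymers with a marked dimer over $x$, so $\xi$ and $\xi_2$ measure their transverse size. With $z_c=t_c^{-2}$, the number $d_Nz_c^N$ lies between $c\,\cN(1/N)$ and $CN^{-2}\chi(1/N)$. Thus for $D=3$ Corollary \ref{cor} gives
\[
d_Nz_c^N=\xi(1/N)^{-3}(\log N)^{O(1)},
\]
which is Family's relation $\theta=3\nu_\perp$.

We prove Theorem \ref{main} first for the Ising model. Everything rests on two identities. Regard $it_u$ as a coupling to a ghost site $\mathfrak g$, and suppose for the moment that it is positive. By the switching lemma \cite{GHS,A82}, $Z_\Lambda^2\langle\tau_x;\tau_y\rangle$ is the weight of pairs of currents with sources $\{x\}\triangle\{y\}$ and $\emptyset$ whose sum does not connect $x$ to $\mathfrak g$. The same holds for $Z_\Lambda^2\langle\tau_x;\tau_u\tau_v\rangle$, with sources $\{x,\mathfrak g\}\triangle\{u,v\}$ and $\emptyset$. The cluster $S$ of $x$ contains an even number of sources. It therefore contains $y$ in the first case, and exactly one of $u,v$ in the second. Summing over the currents outside $S$, and writing $\psi(S)=Z_{\Lambda\setminus S}/Z_\Lambda$, we get
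\begin{align}
R_\Lambda(x,y)&=\sum_Sw_{xy}(S)\,\psi(S)^2,\label{squares}\\
\frac{\partial m_\Lambda(x)}{\partial J_{uv}}&=\sum_S\psi(S)^2\big[w_{xu}(S)\,m_{\Lambda\setminus S}(v)+w_{xv}(S)\,m_{\Lambda\setminus S}(u)\big].\label{dJ}
\end{align}
Here $m_{\Lambda\setminus S}=0$ on $S$. The coefficient $w_{xy}(S)\ge0$ is the weight of pairs of currents on the edges within $S$, with sources $\{x\}\triangle\{y\}$ and $\emptyset$, whose sum connects $S$. It vanishes unless $S$ is connected and contains $x$ and $y$, and it does not depend on the fields. After multiplication by $Z_\Lambda^2$, both identities are between entire functions of the fields, so they hold for all complex $t_u$. For real $t_u$ all partition functions are real, and (\ref{squares}) is a sum of squares.

The first lemma can also be deduced from \cite{CJN}.

\begin{lemma}\label{mono}
Let $0\le t<t_\Lambda$. On the set $Q_t=\{0\le J_{uv}\le\beta,\ 0\le t_u\le t\}$ we have $Z_\Lambda>0$, and $m_\Lambda$, $R_\Lambda$ are nonnegative and nondecreasing in every coupling and every field.
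\end{lemma}

\begin{proof}
Let $t^*>0$ be the supremum of those $t\le t_\Lambda$ for which $Z_\Lambda>0$ on $Q_t$, and take $t<t^*$. On $Q_t$ we have $R_\Lambda\ge0$ by (\ref{squares}). Hence $m_\Lambda\geq0$, since it vanishes at zero field. Deleting sites amounts to setting their couplings and fields to zero, so also $m_{\Lambda\setminus S}\ge0$. By (\ref{dJ}), $m_\Lambda$ increases with the couplings.

It follows that $Z_\Lambda(J,\mathbf t)/Z_\Lambda(J,\mathbf 0)=\exp(-\int m_\Lambda\cdot d\mathbf t)$ is smallest at the corner $J\equiv\beta$, $t_u\equiv t$ of $Q_t$. If $t^*<t_\Lambda$, this bounds $Z_\Lambda$ away from zero on $Q_{t^*}$, contrary to the definition of $t^*$. So $t^*=t_\Lambda$. Finally,
\begin{equation}\label{dpsi}
\frac{\partial\log\psi(S)}{\partial t_v}=m_\Lambda(v)-m_{\Lambda\setminus S}(v)\ge0 .
\end{equation}
Thus the right sides of (\ref{squares}) and (\ref{dJ}) increase with each field, which is the claim about $R_\Lambda$.
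\end{proof}

In particular $m_\Lambda$ and $R_\Lambda$ increase with $\Lambda$, and their limits have the symmetries of the lattice. For a constant field, $Z_\Lambda$ is proportional to $\prod_j\sin(t_j-t)$, with $|\Lambda|$ zeros $t_j\in[t_\Lambda,\pi-t_\Lambda]$. Differentiate the logarithm twice and let $\Lambda$ increase along cubes. This gives $\chi=-dm/d\delta$ and
\begin{equation}\label{spectral}
\chi(\delta)=\int\frac{\rho(dt')}{\sin^2(t'-t)},\quad\text{which is comparable to}\quad\int\frac{\rho(dt')}{(t'-t_c+\delta)^2}.
\end{equation}
We will use the abbreviations
\[
A=\delta\chi,\qquad W=\delta^2\chi,\qquad \ell=W^{-1/D},
\]
so that Theorem \ref{main} compares $\xi$ with $\ell$. By (\ref{spectral}),
\begin{equation}\label{easy}
\chi(\delta/2)\le C\chi(\delta),\qquad |\chi'|\le C\chi/\delta,\qquad c\,\cN\le W\le C,\qquad m\le C/\delta .
\end{equation}
We also write $\bar\chi=\max_x\sum_yR_\Lambda(x,y)$. This is at most $\chi(\delta)$ when all fields are at most $t_c-\delta$.

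The next lemma is a discriminant inequality of the kind that is familiar for stable polynomials \cite{Br07}. Its second part is an analogue of Graham's inequality \cite{G82}.

\begin{lemma}\label{disc}
On $Q_t$ we have $\kappa_\Lambda(x,y,v)^2\le4R_\Lambda(x,y)R_\Lambda(x,v)R_\Lambda(y,v)$. For a constant field $t>0$,
\[
R_\Lambda(x,y)\ge a^2R_\Lambda(x,v)R_\Lambda(y,v),\qquad a=(m_\Lambda(v)+\cot t)^{-1}.
\]
\end{lemma}

\begin{proof}
Adding $h$ to $t_v$ multiplies $Z_\Lambda$ by $\cos h-m_\Lambda(v)\sin h$. Differentiating the logarithm in $t_x$ and $t_y$, we see that $R_\Lambda(x,y)$ is replaced by
\[
R_\Lambda(x,y)+b\,\kappa_\Lambda(x,y,v)+b^2R_\Lambda(x,v)R_\Lambda(y,v),\qquad b=\frac1{\cot h-m_\Lambda(v)}.
\]
As $h$ varies over the reals, $b$ takes every real value. By (\ref{squares}) this quadratic is therefore nonnegative, and the first claim follows. The range $-t\le h\le0$ corresponds to $-a\le b\le0$, where the quadratic is nondecreasing by Lemma \ref{mono}. Its slope and its value at $b=-a$ are thus both nonnegative. Eliminating $\kappa_\Lambda$ between these two inequalities gives the second claim.
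\end{proof}

By the Cauchy-Schwarz inequality,
\begin{equation}\label{kappasum}
\sum_v\kappa_\Lambda(x,y,v)\le2\bar\chi\sqrt{R_\Lambda(x,y)} .
\end{equation}
Integrating in the field and letting $\Lambda\nearrow\Z^D$, we obtain
\begin{equation}\label{lip}
\sqrt{R_\delta(x)}-\sqrt{R_{\delta'}(x)}\le\int_\delta^{\delta'}\chi(s)\,ds\qquad(\delta<\delta').
\end{equation}
The second part of Lemma \ref{disc} shows that $a^2R_\delta(ne_1)$ is supermultiplicative in $n$. Hence $\xi\in(0,\infty]$ exists, and $R_\delta(ne_1)\le C\delta^{-2}e^{-n/\xi}$. Since $\xi$ is monotone in $\delta$, we have $\xi\geq c$.

We also need the inequalities of Messager and Miracle-Sol\'e \cite{MM77} at imaginary field.

\begin{lemma}\label{refl}
Let $\Pi$ be a hyperplane $\{u_i=k\}$ or $\{u_i\pm u_j=k\}$ with $k\in\Z$, and let $\vartheta$ be the reflection in $\Pi$. If $0$ and $x$ lie strictly on the same side of $\Pi$, then $R_\delta(x)\ge R_\delta(\vartheta x)$.
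\end{lemma}

\begin{proof}
Take $\Lambda$ symmetric, and let $\Lambda_+$ be its part strictly on that side. Once the spins on $\Pi$ are fixed, the two sides are independent copies of one system on $\Lambda_+$ with complex fields. The unnormalized expectation of $\frac12(\tau_0-\tau_{\vartheta0})(\tau_x-\tau_{\vartheta x})$ is then $Z_{\Lambda_+}^2R_{\Lambda_+}(0,x)$. Expand this by (\ref{squares}) and sum over the spins on $\Pi$. The result is
\[
R_\Lambda(0,x)-R_\Lambda(0,\vartheta x)=\sum_{S\subset\Lambda_+}w_{0x}(S)\,\psi(S\cup\vartheta S)\ge0. \qedhere
\]
\end{proof}

Thus a step $\pm2e_i$ or $\pm e_i\pm e_j$ that increases the Euclidean norm cannot increase $R_\delta$. Such steps show that, if $|x|\ge D$, then
\begin{equation}\label{mms}
R_\delta(x)\le R_\delta(ne_1)\le R_\delta(y)
\end{equation}
for some $n\ge|x|-D$ and all $y$ with $|y|_1\le n$ and $|y|_1\equiv n$ modulo $2$. Consequently
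\begin{equation}\label{point}
R_\delta(x)\le C\chi\,(1+|x|)^{-D},\qquad R_\delta(x)\le C\delta^{-2}e^{-|x|/\xi}.
\end{equation}
The increment $\sqrt{R_s(x)}-\sqrt{R_{2s}(x)}$ can now be bounded in two ways, by (\ref{lip}) or by the first part of (\ref{point}). Telescoping, and noting that $\sqrt\chi=A\ell^{D/2}$, we find
\begin{equation}\label{dyadic}
\sqrt{R_\delta(x)}\le C\sum_sA(s)\min\Big\{1,\Big(\frac{\ell(s)}{1+|x|}\Big)^{D/2}\Big\}.
\end{equation}
Here and below $\sum_s$ runs over $s=\delta,2\delta,4\delta,\ldots$ up to $\delta_0$. For the last value of $s$ we used (\ref{point}) alone, which suffices because $A$ and $\ell$ are then of order one.

We come to the main step. A cluster in (\ref{squares}) that joins distant points contains a curve. Removing a curve lowers $m_\Lambda$ by a definite amount per unit length, and this forces exponential decay.

\begin{lemma}\label{curve}
For $D\ge3$ we have $\ \xi(\delta)A(\delta)\le C\sum_sA(s)\ell(s)$.
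\end{lemma}

\begin{proof}
Put $\Sigma=\sum_{r\ge0}\max_{|u|\ge r}\sqrt{R_{\delta/2}(u)}$. Then $\Sigma\ge c$. Since $D/2>1$ and $\ell\ge c$, (\ref{dyadic}) and (\ref{easy}) give
\begin{equation}\label{Sigma}
\Sigma\le C\sum_sA(s)\ell(s).
\end{equation}
Fix $x$ with $|x|=n\geq1$. Take $\Lambda$ so large that $\sum_vR_\Lambda(u,v)\ge\chi(\delta)/2$ at $t=t_c-\delta$ for all $|u|\le n$. By Lemma \ref{mono} this persists for $t_c-\delta\le t\le t_c-\delta/2$, and we let $t$ lie in that interval.

Let $S$ be connected and contain $0$ and $x$. Choose $K\subset S$ with exactly one site of each norm $1,\ldots,n$. For $0\le h\le t$, let $m^h_\Lambda$ be computed with the field lowered by $h$ on $K$. Deleting $S$ lowers $m_\Lambda$ still further, so by (\ref{dpsi})
\[
\frac{d}{dt}\log\psi(S)\ge g(h):=\sum_v\big[m_\Lambda(v)-m^h_\Lambda(v)\big].
\]
We have $g(0)=0$ and $g'(0)=\sum_{u\in K}\sum_vR_\Lambda(u,v)\ge n\chi(\delta)/2$. By (\ref{kappasum}) and Lemma \ref{mono},
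\[
-g''(h)\le2\chi(\delta/2)\sum_{u,u'\in K}\sqrt{R_{\delta/2}(u-u')}\le Cn\chi(\delta)\Sigma .
\]
Taking $h=c/\Sigma$ with $c$ small gives $g(h)\ge cn\chi(\delta)/\Sigma$. Now integrate over $t$, insert the result in (\ref{squares}), and let $\Lambda\nearrow\Z^D$:
\[
R_\delta(x)\le R_{\delta/2}(x)\,e^{-c|x|A(\delta)/\Sigma}\le\chi(\delta/2)\,e^{-c|x|A(\delta)/\Sigma}.
\]
Hence $\xi A\le C\Sigma$, and (\ref{Sigma}) completes the proof.
\end{proof}

In particular $\xi$ is finite. It remains to compare different scales. Deriving a mass gap from the Lee-Yang theorem by subharmonicity is an idea of Penrose and Lebowitz \cite{PL74}; see also \cite{GRS75,FR12}. We apply it at the tip of the slit formed by the zeros.

\begin{lemma}\label{slit}
Let $t_*=t_c$ or $t_\Lambda$, and let $f(\zeta)$ be $R_\Lambda(x,y)$ at the constant field $t_*-\zeta$. Let $0<s\le s'\le2\delta_0$ and $E\geq0$. If $C_1$ is a sufficiently large constant and $f(s')\le C_1s'^{-2}e^{-E}$, then
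\[
f(s)\le C_1s^{-2}\exp\big(-cE\sqrt{s/s'}\big).
\]
\end{lemma}

\begin{proof}
The Lee-Yang theorem says that $Z_\Lambda\ne0$ when all the $it_u$ have positive real part. Write $Z_\Lambda=Z^+e^{it_x}+Z^-e^{-it_x}$; then $|Z^-|\le|Z^+|$ in that region. So $|m_\Lambda(x)|\le\coth\epsilon$ when all these real parts are at least $\epsilon$. Cauchy's estimate in $t_y$ and spin-flip symmetry give $|f(\zeta)|\le C|\mathrm{Im}\,\zeta|^{-2}$ for $|\zeta|\le100\delta_0$.

The function $f$ is also analytic across the interval $(0,100\delta_0)$. On a circle with real center $p$ and radius $r$ we have $|(\zeta-p)^2-r^2|=2r|\mathrm{Im}\,\zeta|$. Apply the maximum principle to $((\zeta-p)^2-r^2)^2f(\zeta)$, with $r=0.9p$. Together with the previous bound this gives
\[
|f(\zeta)|\le C\,\mathrm{dist}\big(\zeta,(-\infty,0]\big)^{-2}\qquad\text{for }|\zeta|\le50\delta_0 .
\]

Put $\zeta=\omega^2$ and $\Omega=\{\mathrm{Re}\,\omega>\frac12\sqrt s,\ |\omega|<4\sqrt{s'}\}$. On $\Omega$ the above distance is at least $s/4$, so $|f|\le C_1s^{-2}$. On the segment $I=[\sqrt{s'},2\sqrt{s'}]$ we have $0\le f\le C_1s^{-2}e^{-E}$, by monotonicity. The harmonic measure of $I$ in $\Omega\setminus I$, seen from $\sqrt s$, is at least $c\sqrt{s/s'}$. Indeed, Brownian motion travels a distance of order $\sqrt{s'}$ away from the line $\mathrm{Re}\,\omega=\frac12\sqrt s$ with at least this probability, and then hits $I$ with probability at least $c$. The lemma follows because $\log|f|$ is subharmonic.
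\end{proof}

Take $t_*=t_c$, use (\ref{point}), and let $\Lambda\nearrow\Z^D$. We get
\begin{equation}\label{scale}
s\,\xi(s)^2\le Cs'\,\xi(s')^2\qquad(s\le s'\le\delta_0),
\end{equation}
and in particular $\xi(\delta)\le C\delta^{-1/2}$.

We can now prove the upper bound in (\ref{maineq}). Let $D=3$ and $\phi=\xi/\ell$. Since $A=\ell^{-3}/\delta$, Lemma \ref{curve} reads
\[
\frac{\phi(\delta)^3}{\delta\,\xi(\delta)^2}\le C\sum_s\frac{\phi(s)^2}{s\,\xi(s)^2}.
\]
By (\ref{scale}), this implies $\phi(\delta)^3\le C|\log\delta|\,\bar\phi^2$, where $\bar\phi=\sup_{\delta\le s\le\delta_0}\phi(s)<\infty$. The same inequality at each point of $[\delta,\delta_0]$ gives $\bar\phi^3\le C|\log\delta|\,\bar\phi^2$. Hence $\xi\le C\ell|\log\delta|$.

For the lower bound, take $\Lambda$ so large that $s':=t_\Lambda-t_c+\delta\le2\delta$. By (\ref{point}) and Lemma \ref{slit} with $t_*=t_\Lambda$, at the field $t=t_\Lambda-s$, $0<s\le s'$, we have
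\[
R_\Lambda(x,y)\le Cs^{-2}e^{-|x-y|/L},\qquad L=C\xi(\delta)\sqrt{\delta/s}\le Cs^{-1/2}.
\]
So the sites with $|x-y|>CL|\log s|$ contribute at most $1$ to $\sum_y\sqrt{R_\Lambda(x,y)}$. The other sites contribute at most $C\bar\chi^{1/2}(L|\log s|)^{D/2}$, by Cauchy-Schwarz. The function $\bar\chi$ is locally Lipschitz in $t$ and is at least $c$. Summing (\ref{kappasum}) over $y$ therefore gives, almost everywhere,
\begin{equation}\label{joseph}
\frac{d}{ds}\,\bar\chi^{-1/2}\le C\big(\xi(\delta)\sqrt{\delta/s}\,|\log s|\big)^{D/2}.
\end{equation}
As $s\to0$ we have $\bar\chi\to\infty$, because $t_\Lambda$ is a zero of $Z_\Lambda$. For $D=3$ the right side is integrable. Integrating up to $s'$, where $\bar\chi\le\chi(\delta)$, we get $\chi(\delta)^{-1/2}\le C\delta(\xi|\log\delta|)^{3/2}$. This says $\ell\le C\xi|\log\delta|$, and Theorem \ref{main} is proved for the Ising model.

We turn to dimers. Heilmann and Lieb \cite{HL72} proved (\ref{squares}) in the form
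\begin{equation}\label{HL}
R_\Lambda(x,y)=\sum_{\gamma}\psi(\gamma)^2,
\end{equation}
the sum being over self-avoiding paths from $x$ to $y$. They also proved that $Z_\Lambda\ne0$ when all $\mathrm{Im}\,\lambda_u>0$. This gives $|m_\Lambda(x)|\le1/\mathrm{Im}\,\lambda_x$ there, as needed in Lemma \ref{slit}. Formula (\ref{spectral}) holds without the sine. Adding $h$ to $t_v$ multiplies $Z_\Lambda$ by $1-hm_\Lambda(v)$, and $h$ may be any negative number, so Lemma \ref{disc} holds with $a=1/m_\Lambda(v)$.

For Lemmas \ref{mono} and \ref{refl} we use heaps \cite{V86}. A heap is obtained by dropping finitely many dimers in succession. It is ordered by the transitive closure $\preceq$ of the relation ``lies under an overlapping dimer'', and a pyramid is a heap with one minimal dimer. Give the dimer $e=uv$ the weight $z_e=(\lambda_u\lambda_v)^{-1}$. Then
\[
\log Z_\Lambda=\sum_u\log\lambda_u-\sum_{\bn}\mu(\bn).
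\]
Here $\bn=(n_e)$ is a nonzero vector of multiplicities, and $\mu(\bn)\ge0$ is the weight of the pyramids with these multiplicities, divided by $|\bn|=\sum_en_e$. The heaps whose minimal dimers all lie in a set $F$ of edges have total weight
\begin{equation}\label{heap}
Y(F)=\exp\sum_{\bn\text{ meets }F}\mu(\bn).
\end{equation}
These series converge when all $\lambda_u>-t_\Lambda$. In particular $\lambda_0m_\Lambda(0)$ is the weight of the family $\mathcal H$ consisting of the empty heap and the pyramids whose lowest dimer covers $0$. So $m_\Lambda$ and $R_\Lambda$ are series in the $1/\lambda_u$ with nonnegative coefficients that increase with $\Lambda$. This is Lemma \ref{mono}.

Given a set of sites $\Pi\not\ni0$, factor $H\in\mathcal H$ as $H_0H_1$, where $H_0$ is the largest down-set with at most one dimer on each site of $\Pi$. Given $H_0$, the factor $H_1$ is an arbitrary heap each of whose minimal dimers covers a site of
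\[
U=\{\text{sites of $\Pi$ covered by $H_0$}\}.
\]
For $x\neq0$, let $R^\Pi(x)$ be the part of $R_\delta(x)$ in which the marked dimer over $x$ belongs to $H_0$. Suppose $\Pi$ is a hyperplane as in Lemma \ref{refl}. Then $H_0$ cannot cross $\Pi$, since a chain that crosses it has two dimers on one site of $\Pi$. The weights of the possible $H_1$ are symmetric under $\vartheta$. Hence
\begin{equation}\label{images}
R_\delta(x)-R_\delta(\vartheta x)=R^\Pi(x)\ge0 .
\end{equation}
For $x=0$ the left side has an additional positive term. This is Lemma \ref{refl}. The rest of the proof of Theorem \ref{main} is unchanged.

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{main} gives $W\approx\xi^{-3}$, and with it the statements about $\sigma$ and $\nu$. By (\ref{maineq}), (\ref{easy}) and (\ref{scale}),
\[
\cN(s)\le C|\log\delta|^6(s/\delta)^{3/2}W(\delta)\qquad\text{for all }s\ge\delta .
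\]
Splitting (\ref{spectral}) dyadically, we get $W(\delta)\le C\cN(k\delta)+C|\log\delta|^6k^{-1/2}W(\delta)$ for $k\geq1$. Take $k=C'|\log\delta|^{12}$ with $C'$ large. Then $\cN(k\delta)\ge cW(\delta)\ge ck^{-2}W(k\delta)$, and so $\cN\approx W$.

Next, squaring (\ref{dyadic}) and summing over $|x|\le r$, $r\geq1$, gives
\[
\sum_{|x|\le r}R_\delta(x)\le C|\log\delta|\sum_s\frac{r\chi(s)}{\ell(s)}\le C|\log\delta|^C\,\frac{r\chi(\delta)}{\xi(\delta)} .
\]
In the last step we used $\chi(s)/\ell(s)=(s\,\ell(s)^2)^{-2}$, (\ref{maineq}) and (\ref{scale}). Thus half of $\chi$ comes from $|x|\ge\xi|\log\delta|^{-C}$. By (\ref{point}), the sites with $|x|\ge C\xi|\log\delta|$ are negligible, even with the weight $|x|^2$. Hence $\xi_2\approx\xi$. It also follows that some $x$ with $|x|\approx\xi$ has $R_\delta(x)\ge c|\log\delta|^{-3}\chi\xi^{-3}$.

Suppose now that $\sigma>0$ is a true limit, so that $m$ is bounded. The last lower bound equals $\xi^{-6\sigma/(1+\sigma)+o(1)}$. By (\ref{mms}) it extends to all $y$ of one parity with $|y|_1\le|x|-3$. Lemma \ref{disc} extends it to the other parity at the cost of a constant. Thus $R_0(y)\ge|y|^{-6\sigma/(1+\sigma)+o(1)}$.

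Conversely, in any dimension, if $0<\sigma'<\sigma\le\frac12$ then $\chi(s)\le Cs^{\sigma'-1}$. The terms of (\ref{dyadic}) are then at most $C\min\{s^{\sigma'},s^{(\sigma'-1)/2}|x|^{-D/2}\}$, and so
\begin{equation}\label{upperR}
R_0(x)\le C|x|^{-2D\sigma'/(1+\sigma')}.
\end{equation}
For $D=3$ the condition $\sigma\le\frac12$ follows from $\nu\le\frac12$. Therefore $\eta$ is a true limit and $1+\eta=6\sigma/(1+\sigma)$.
\end{proof}

It remains to prove Theorem \ref{high}. We begin with a tree-graph bound. In (\ref{HL}), let $|\gamma|$ be the number of sites of $\gamma$. Then $\psi(\gamma)$ is a product of $|\gamma|$ factors $m_{\Lambda'}(v)\ge1/\lambda$ with $\Lambda'\subset\Lambda$, and each factor has $t$-derivative at most $\bar\chi$. Cutting a path after a marked site gives $\sum_\gamma|\gamma|\psi(\gamma)^2\le\bar\chi+2D\bar\chi^2$, where the sum is over paths from a given site. So $d\bar\chi/dt\le C\bar\chi^3$. Integrating from $t_\Lambda$, we find
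\begin{equation}\label{mf}
\bar\chi\ge c(t_\Lambda-t)^{-1/2},\qquad\chi\ge c\delta^{-1/2},\qquad\sigma\le\tfrac12 .
\end{equation}

In higher dimensions a curve is too thin for the argument of Lemma \ref{curve}. We replace it by the set of all dimers below a marked one.

\begin{lemma}\label{interval}
For the dimer gas with $m$ bounded, $\ \delta\chi^2\le C\sum_xR_\delta(x)^{3/2}$.
\end{lemma}

\begin{proof}
For edges $e,f$ of $\Z^D$ put
\[
P=\sum\mu(\bn)n_e,\qquad r(e,f)=\sum\mu(\bn)n_en_f,\qquad X=\sum_fr(e,f).
\]
These count pyramids with lowest dimer at $e$ that are, respectively, unmarked, marked at a dimer in position $f$, and marked anywhere. By symmetry $P$ and $X$ do not depend on $e$, and by hypothesis $c\le P\le C$. A dot will denote $z\,d/dz$.

If $x\in e$ and $y\in f$, then $r(e,f)\le\lambda^2R_\delta(x-y)$ coefficient by coefficient. Also $\lambda^2\chi=1+2DP+4DX$, with $P\le X$. Using (\ref{kappasum}) and (\ref{easy}), we obtain
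\begin{equation}\label{convert}
r\le CR_\delta,\qquad\dot r\le C\chi\sqrt{R_\delta},\qquad c\chi\le X\le C\chi,\qquad\dot X\le C\chi/\delta .
\end{equation}

In a pyramid with lowest dimer at $e$ and marked dimer $q$, let $\Gamma=\{u:u\preceq q\}$. The other dimers form an arbitrary heap whose minimal dimers lie in the set $F_\Gamma$ of edges overlapping $\Gamma$. So $X=\sum_\Gamma w(\Gamma)$ with $w(\Gamma)=z^{|\Gamma|}Y(F_\Gamma)$. Give the pair $(\Gamma,\bn)$ the weight $w(\Gamma)\mu(\bn)|\bn|$. Let $V=\sum_{u\in\Gamma}n_u$, where $n_u$ is the multiplicity in $\bn$ of the edge that $u$ occupies. By (\ref{heap}), the pairs with $V>0$ have total weight at most $\dot X$. We estimate the first two moments of $V$.

The dimers weakly above a given dimer form an arbitrary pyramid, whatever the remaining dimers are. Placing a further mark in that pyramid replaces a factor $P$ by $X$. Hence $\sum w(\Gamma)|\Gamma|=X^2/P$, and the first moment of $V$ is $X^3/P$.

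The second moment is $\sum_\Gamma w(\Gamma)\sum_{u,u'\in\Gamma}\dot r(u,u')$. By lattice symmetry we may fix the position $f$ of $u$ and sum over $e$ instead. Let $g$ be the position of $u'$, and write $r=r(f,g)$. By the same factorization, configurations in which $u$ and $u'$ are comparable have weight at most $2X^2r/P^2$.

If $u$ and $u'$ are incomparable, the dimers weakly above one of them form a heap with exactly two minimal dimers, at $f$ and $g$. Let $G\ge z^2$ be the weight of such heaps, and $G_*$ their weight with a mark above both $u$ and $u'$. The remaining dimers form a pyramid overlapping both $f$ and $g$; let $T$ be the weight of such pyramids, summed over $e$. The incomparable configurations have weight $TG_*$. Stacking the two parts without the extra mark gives a pyramid marked at $f$ and $g$, so $TG\le\dot r$.

To compute $G_*$, remove the pyramid above $u'$. What is left is a pyramid based at $f$ that does not overlap $g$, and these have weight $P-r/P$. Thus $G=P^2-r$, and a mark above $u'$ gives the weight $(P-r/P)X$. The same holds for $u$. Every dimer is above at least one of $u,u'$, so
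\[
G_*=2(P-r/P)X-\dot G=\dot r-2rX/P\le\dot r .
\]
Therefore $TG_*\le C\dot r^2$. The Cauchy-Schwarz inequality now gives
\[
X^6\le C\dot X\sum_g\big(X^2r(f,g)+\dot r(f,g)^2\big)\,\dot r(f,g),
\]
and (\ref{convert}) turns this into the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
(a) Since $m$ is bounded, $\sigma\ge0$. Put $2\Delta=D-2+\eta\geq0$, so that the second expression in the minimum is $\Delta/(D-\Delta)$.

We first show that $\eta\le0$. We combine (\ref{images}) with an inequality of Simon-Lieb type, as Duminil-Copin and Panis \cite{DP25} did with reflected currents. Factor heaps as $H_0H_1$ using $\Pi=\{|u|=n\}$, $n\ge2$. Then $H_0$ stays in the cube $\{|u|\le n\}$. Let $p(u)$ be the weight of the heaps with $u\in U$. For $|y|>n$, a marked dimer over $y$ lies in $H_1$. Differentiating (\ref{heap}) in $\lambda_y$ and using a union bound over $U$, we get
\[
R_\delta(y)\le\sum_{|u|=n}p(u)R_\delta(y-u).
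\]
Sum over $y$. Since $\chi\to\infty$ while $R_0$ is finite, $\liminf_{\delta\to0}\sum_up(u)\ge1$.

A dimer of $H_0$ that covers $u\in\Pi$ also covers a neighbor $u'$ with $|u'|=n-1$. Replacing $\Pi$ by the hyperplane through the corresponding face only enlarges $H_0$. So by (\ref{images}), $p(u)\le\lambda^2[R_\delta(u')-R_\delta(2u-u')]$. Hence
\[
c\le\sum_{v\in\Z^{D-1},\,|v|<n}\big[R_0(n-1,v)-R_0(n+1,v)\big].
\]
The brackets are nonnegative for every $v$. For $L<n\le2L$ we may thus extend the sum to $|v|\le2L$ and add over $n$. The sum telescopes, and gives $\max_{|x|\ge L}R_0(x)\ge cL^{2-D}$. This proves $\eta\le0$.

By (\ref{mf}) and (\ref{upperR}), $\sigma\le\min\{\frac12,\Delta/(D-\Delta)\}$. For the converse we may assume $\Delta>0$. Let $0<\Delta'<\min\{\Delta,D/3\}$, so that $R_\delta(x)\le C(1+|x|)^{-2\Delta'}$. Splitting the sum at $|x|=r=\chi^{1/(D-2\Delta')}$, we have
\[
\sum_xR_\delta(x)^{3/2}\le Cr^{D-3\Delta'}+Cr^{-\Delta'}\chi\le C\chi^{1-\Delta'/(D-2\Delta')}.
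\]
Lemma \ref{interval} then gives $\chi\le C\delta^{-(D-2\Delta')/(D-\Delta')}$, that is, $\sigma\ge\Delta'/(D-\Delta')$. Letting $\Delta'$ increase to $\min\{\Delta,D/3\}$ proves the formula. If $D\le6$, then $\eta\le0$ makes $\Delta/(D-\Delta)\le\frac12$.

(b) If $m$ is unbounded then $\sigma\le0$, and otherwise $\sigma\le\frac13$ by (a). For any $\epsilon>0$ we have $W(s)\le Cs^{1+\sigma-\epsilon}$. Lemma \ref{curve} with $D=4$ therefore gives
\[
\frac{\xi W}{\delta}\le C\sum_s\frac{W(s)^{3/4}}s\le C\delta^{\frac34(1+\sigma-\epsilon)-1},
\]
the last exponent being negative. Along a sequence on which $W=\delta^{1+\sigma+o(1)}$, this yields $4\nu\le1+\sigma$.

For the other direction, integrate (\ref{joseph}) over $\delta^5\le s\le s'$, and use (\ref{mf}) at the lower endpoint. We get $\chi^{-1/2}\le C\delta^{5/4}+C\delta\,\xi^2|\log\delta|^3$. The first term is negligible, since $\chi^{-1/2}\ge c\delta$. So $\xi^4\ge cW^{-1}|\log\delta|^{-6}$ for all small $\delta$, and $4\nu\ge1+\sigma$.
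\end{proof}

In summary, hyperscaling holds at the three-dimensional Yang-Lee edge for a geometric reason. The Lee-Yang theorem forces the fractal dimension $1/\nu$ to be at least two, and in three dimensions a curve cannot avoid objects of that dimension. For directed branched polymers, the part of the polymer below a given dimer plays the role of the curve up to six transverse dimensions. We have not shown that the exponents are true limits, nor removed the logarithms in (\ref{maineq}). We have also not treated the Ising model for $D\ge4$, or the first relation in (\ref{hyper}) for dimers with $D=5,6$.

\end{document}
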